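\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\La{\mathcal L}\def\X{\mathcal X}\def\Co{\mathcal C}
\def\Rg{\mathcal R}\def\Nb{\mathcal N}
\def\SO{\mathrm{SO}(3)}\def\ii{\mathrm i}\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title[A Dislocation Line in Three Dimensions]{Existence and Stability of a Dislocation Line in a Three-Dimensional Particle System}
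\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider infinitely many identical atoms in $\R^3$, interacting at zero temperature through a frame-indifferent many-body potential of finite range. We prove that whenever a Bravais lattice is a non-degenerate, stress-free ground state, there is also a ground state containing a dislocation line. Its energy cannot be lowered by moving, adding or removing finitely many atoms. Its core has an unbounded component, it has a non-zero Burgers vector around arbitrarily large circuits, and its distortion in a ball of radius $R$ is of exact order $R\log R$. No reference lattice, periodicity along the line or separation of defects is imposed. The proof is a descent through length scales, based on a rigidity estimate which is insensitive to the energy stored near a set of dimension close to one.
\end{abstract}

\maketitle

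\section{Introduction}

A dislocation is a line along which the order of a crystal fails for a topological reason: a circuit of atoms around the line does not close when its steps are repeated in the perfect lattice. Such lines govern the plastic behaviour of metals, and they are the basic objects of models ranging from molecular statics to continuum elasticity \cite{HL}. These models presuppose that interatomic forces can sustain a dislocation as a stable, localised structure. In this paper we prove that they can, for a three-dimensional system of indistinguishable atoms which are not attached to any lattice.

The first theorem of this kind is due to Hudson and Ortner \cite{HO14}. They treated columns of atoms as rigid rods sliding along their axes, and found a screw dislocation which is stable under all finite energy perturbations of that form. Locally stable configurations in such models were constructed in \cite{ADGP,HO15}. The published existence results known to us all concern scalar displacements of a two-dimensional lattice. For vectorial many-body models there is a detailed theory of far fields and of numerical approximation, initiated in \cite{EOS} and continued in \cite{BHO,BH}. That theory deals with straight lines, and takes the existence of the equilibrium as a hypothesis.

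A second body of work concerns the asymptotic energy of dislocations. Discrete planar edge dislocations are treated in \cite{ADLPP,ADPP}. In three dimensions, line tension energies have been derived for dilute dislocations from linear elasticity \cite{CGO15}, from nonlinear elasticity \cite{GMS,CGM}, and from a lattice model \cite{CGO24} in the framework of \cite{AO}. These results identify the leading term of the energy, but do not produce an equilibrium on the atomic scale.

Particle systems without a reference lattice have mostly been studied in connection with crystallisation \cite{Th,FT,BL} and with interfaces \cite{KZ}. A description of their elastic states and defects by locally fitted lattices was proposed in \cite{LM}, and we use the same idea. We take crystallisation, in a quantitative form, as our main hypothesis, and we deduce from it that a dislocated ground state exists.

The difficulty is one of compactness. Boundary conditions can force a dislocation through a box of side $L$ at a cost of order $L\log L$. This is enough energy for the core to open into a hole, a ribbon or a bundle of lines whose width grows with $L$. The limit $L\to\infty$ could then be a free surface, a planar fault or a perfect crystal. In \cite{HO14} compactness is obtained after subtracting the energy of the explicit elastic solution. In three dimensions we have no such reference state, since even the leading coefficient of the energy results from a relaxation over microstructures of the line \cite{CGO15}. Our argument is therefore designed to need no sharp constant.

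\subsection{Outline}
In \S\ref{sec:prelim} we define the distortion, the core and the Burgers vectors of a configuration. The assumptions and the main result, Theorem \ref{th:main}, are stated in \S\ref{sec:main}. In \S\ref{sec:energy} we bound the energy of a minimiser in a cube by the oscillation of its lattice orientation. The rigidity estimates and the descent through scales occupy \S\ref{sec:proof}. Appendix \ref{app} contains two elementary verifications.

\section{Geometric and Topological Preliminaries}\label{sec:prelim}

We write $B_r(x)$ for the closed ball of radius $r$, and $W_r(x)$ for the closed axis-parallel cube of side $r$, centred at $x$. The centre is omitted if it is $0$. For a cube $W$, $\lambda W$ is its concentric dilate and $f_W$ is the mean of $f$ over $W$. A \emph{continuum} is a compact connected set. Constants in $\lesssim$ depend only on the model unless stated otherwise. Throughout,
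\[
p:=7/5 .
\]

\subsection{Configurations and their distortion}
Let $\La\subset\R^3$ be a Bravais lattice whose shortest vectors have length $1$. Let $a_1,a_2,a_3$ be a basis, let $k_1,k_2,k_3$ be the dual basis, and put $\ell:=\sum_j|a_j|$. Rigid motions are understood to preserve orientation. A \emph{symmetry} is a rigid motion preserving $\La$, and $G\subset\SO$ is the finite group of linear parts of symmetries.

Fix a hard core distance $h\in(0,1)$. The set $\X$ of \emph{configurations} consists of all $X\subset\R^3$ whose points, called atoms, have mutual distances at least $h$. Put $d_X:=\min\{\dist(\cdot,X),1\}$. The set $\X$ is compact for locally uniform convergence of $d_X$. We say that $X$ is \emph{$\eps$-close to $L$ on $U$} if $|d_X-d_L|\le\eps$ on $U$.

Fix $R_0\ge10\ell$. For $y\in\R^3$ and $Q\in\SO$ define
\begin{align*}
\delta(y)&:=\min\{\eps : X\text{ is $\eps$-close on $B_{R_0}(y)$ to a rigid copy of }\La\},\\
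\delta^Q(y)&:=\min\{\eps : X\text{ is $\eps$-close on $B_{2R_0}(y)$ to a translate of }Q^T\La\}.
\end{align*}
Both are continuous in $y$, $X$ and $Q$. The \emph{distortion} of $X$ in $U$ is
\[
D(X;U):=\sum_{x\in X\cap U}\delta(x)^2,\qquad D(X):=D(X;\R^3).
\]
It is quadratic in small elastic strains, and each atom at a defect or a free surface contributes an amount of order one. Changing $R_0$ changes $D(X)$ by a bounded factor; see \S\ref{app:charts}. It is convenient to spread the distortion into a bounded density,
\[
e(y):=\sum_{x\in X\cap B_{4R_0}(y)}\delta(x)^2,\qquad E(U):=\int_Ue .
\]
Then $e(y)\lesssim E(W_1(y))$, and $D(X;W_r(x))\lesssim E(W_r(x))\lesssim D(X;W_{r+8R_0}(x))$ for $r\ge1$.

\subsection{Local charts}
Where $X$ resembles the lattice, it can be mapped to $\La$ by a smooth map which is determined up to a symmetry. The proof of the following lemma is given in \S\ref{app:charts}.

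\begin{lemma}\label{lem:charts}
For every $X\in\X$ there are an open set $\Omega$, a smooth function $\chi:\R^3\to[0,1]$ supported in $\Omega$, and a family of smooth $\R^3$-valued maps $\varphi$, called charts, whose domains cover $\Omega$. Near each point of $\Omega$, the charts are the compositions of any one of them with the symmetries. Writing $F=\nabla\varphi$, we have:
\begin{enumerate}
\item[(a)] $\dist(F,\SO)\le\frac14$ and $\dist(F,\SO)+|\nabla F|\lesssim\sqrt e$ on $\Omega$. Moreover $|\nabla\chi|\lesssim e$, and $e\gtrsim1$ where $0<\chi<1$.
\item[(b)] For $y\in\Omega$ and $Q\in\SO$, put $u(y)=\varphi(y)-Qy$. Then $X$ is $C(\sqrt{e(y)}+|F(y)-Q|)$-close on $B_{2R_0}(y)$ to $Q^T(\La-u(y))$.
\item[(c)] If $\delta^Q(y)$ is small enough, then $\chi(y)=1$ and $\dist(F(y),GQ)\lesssim\delta^Q(y)$.
\end{enumerate}
\end{lemma}

\subsection{Orientation and phases}
The group $G$ acts freely from the left on $\Nb:=\{F:\dist(F,\SO)<\frac12\}$. Embed the quotient manifold in a Euclidean space and append a coordinate equal to $1$. This gives a smooth $G$-invariant map $\Phi$ on $\Nb$. We define the \emph{orientation field} and the \emph{misfit} relative to $Q$ by
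\[
\omega:=\chi\,\Phi(F),\qquad m_Q:=|\omega-\Phi(Q)|+\sqrt e .
\]
The field $\omega$ is smooth and single valued on $\R^3$, and $|\nabla\omega|\lesssim\sqrt e$. By Lemma \ref{lem:charts},
\begin{equation}\label{eq:misfit}
1-\chi+\chi\dist(F,GQ)\lesssim m_Q\lesssim1,\qquad
\delta^Q(y)\lesssim m_Q(y)\lesssim\int_{B_{6R_0}(y)}\delta^Q .
\end{equation}
For the last bound we also used that $\delta(x)\le\delta^Q(y')$ when $|x-y'|\le R_0$.

Let $\zeta=\zeta(F)\in[0,1]$ be a fixed smooth cut-off function of $\dist(F,GQ)$, equal to $1$ near $GQ$. We take its support so small that the neighbourhoods of different points of $GQ$ are disjoint. Put $\alpha:=\chi\,\zeta(F)$. Where $\alpha>0$ we always use the charts with $F$ near $Q$. They differ by lattice translations, so $u=\varphi-Qy$ is well defined in $\R^3/\La$. The \emph{phases} and the \emph{elastic displacement gradient} relative to $Q$ are the smooth fields
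\[
\psi_j:=\alpha\exp(2\pi\ii\,k_j\cdot u)\quad(j=1,2,3),\qquad \beta:=\alpha^2(F-Q).
\]
They satisfy
\begin{equation}\label{eq:phases}
1-|\psi_j|+|\nabla\psi_j|+|\beta|\lesssim m_Q,\qquad
\operatorname{Im}(\overline{\psi_j}\nabla\psi_j)=2\pi\beta^Tk_j .
\end{equation}

\subsection{The core and the Burgers vector}
Fix $\eps_1>0$ so small that $\delta^I(y)<\eps_1$ implies $\alpha(y)=1$ for all $Q$ in a fixed neighbourhood of the identity $I$.

\begin{definition}[Core and Burgers vector]
The \emph{core} of $X$ is the closed set $\Co:=\{y:\delta^I(y)\ge\eps_1\}$. The \emph{Burgers vector} of a closed curve $\gamma\subset\R^3\setminus\Co$ is $\oint_\gamma F\,dy\in\La$, computed in the charts with $F$ near $I$.
\end{definition}

Thus the core is the region where $X$ does not resemble a translate of $\La$, and the Burgers vector is the usual closure failure of a circuit.

\section{Main Result}\label{sec:main}

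\subsection{Energy differences}
The energy of an atom $x\in X$ is $V(X-x)$, where $V$ is a function on $\{X\in\X:0\in X\}$. If $X$ and $Y$ agree outside a bounded set, we put
\[
H(Y;X):=\sum_{y\in Y}V(Y-y)-\sum_{x\in X}V(X-x),
\]
where all but finitely many terms cancel by the first of the following assumptions.
\begin{enumerate}
\item[(V1)] $V$ is continuous, depends only on $X\cap B_{r_V}$ for some $r_V$, and $V(QX)=V(X)$ for $Q\in\SO$.
\item[(V2)] There is $h'>h$ such that $H(X\setminus\{x\};X)<0$ whenever $x,x'\in X$ and $0<|x-x'|<h'$.
\item[(V3)] Let $\Rg:=(\La\cap B_{r_V+1})\setminus\{0\}$. There are vectors $f_\xi$ with $\sum_{\xi\in\Rg}f_\xi\otimes\xi=0$ such that, for small $v=(v_\xi)$,
\[
V\big(\{0\}\cup\{\xi+v_\xi:\xi\in\Rg\}\big)=\sum_{\xi\in\Rg}f_\xi\cdot v_\xi+O(|v|^2).
\]
\item[(V4)] There is $c>0$ such that $H(X;\La)\ge c\,D(X)$ whenever $X$ agrees with $\La$ outside a bounded set.
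\end{enumerate}
From now on we take $R_0\ge r_V+10\ell$.

\begin{remark}\label{rem:examples}
Assumption (V2) expresses short range repulsion, and makes the hard core constraint inactive. Assumption (V3) says that energy is measured from the cohesive energy of $\La$, and that $\La$ carries no stress. Assumption (V4) is the crystallisation hypothesis: $\La$ is a non-degenerate ground state. It concerns only compact perturbations of the perfect lattice, and $V$ need not have a sign. No relation between the constants is required, in contrast to condition $(\psi5)$ of \cite{HO14}.

For every Bravais lattice, including BCC and FCC, the assumptions hold for
\[
V(X)=\delta(0)^2+K\sum_{x\in X\setminus\{0\}}(h''-|x|)_+^2,\qquad h<h'<h''<1,
\]
if $K$ is large. In \S\ref{app:example} we verify them for a smooth potential with only pair and bond angle terms.
\end{remark}

\begin{definition}[Stable equilibrium]
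A configuration $X$ is \emph{minimal} in a bounded set $K$ if $H(Y;X)\ge0$ for all $Y\in\X$ with $Y\setminus K=X\setminus K$. It is a \emph{globally stable equilibrium}, or ground state, if it is minimal in every bounded set.
\end{definition}

This is the analogue of the notion used in \cite{HO14}. The competitors may have a different number of atoms. They may displace a dislocation by glide or climb, bend it, split it, or surround it with loops, voids and rotated grains.

\subsection{Statement of the main result}

\begin{theorem}[Existence of a dislocation line]\label{th:main}
Assume {\rm(V1)--(V4)}. There are a globally stable equilibrium $X$ and constants $c,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] The origin belongs to an unbounded connected component of the core.
\item[(ii)] For all $R\ge C$,
\[
cR\log R\le D(X;B_R)\le CR\log R,\qquad \fint_{B_R}\delta^I\le C\,\frac{\log R}R .
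\]
\item[(iii)] There are $b\in\La\setminus\{0\}$, a square loop $\gamma$ and scales $s_n\to\infty$ such that, for every $n$, the loop $s_n(y+\gamma)$ avoids the core and has Burgers vector $b$ for all $y$ in a subset of $W_1$ of measure at least $c$.
\end{enumerate}
\end{theorem}

By (ii), $X$ is a single crystal at large distances, and at most $O(R\log R)$ of the atoms in $B_R$ have a defective environment. This excludes infinite surfaces, faults and grain boundaries. By (iii), the Burgers vector is seen by a positive proportion of macroscopic circuits, so it does not come from small loops or from a narrow dipole.

\begin{proof}[Outline of the proof]
Consider a large cube of side $r$ in which a configuration is minimal, which is crossed by the core, and in which $E\le Ar\log r$.
\begin{enumerate}
\item We find a much smaller cube, of side $s$ and centred on the core, in which all but $O(As)$ of the energy lies near a set of dimension close to one.
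\item In that cube the orientation oscillates by only $O(\sqrt A/s)$. The square root is essential. It appears because energy of order $s$ cannot pay for a macroscopic dislocation.
\item A comparison argument then replaces $A$ by $C\min\{A^{1/2},A^{7/6}\}$ at the smaller scale.
\item For large $A$ this is an improvement, and we iterate down to the atomic scale. This gives compactness. For small $A$ it is also an improvement, and the iteration leads to a contradiction. This gives the lower bound in (ii), from which (iii) follows.\qedhere
\end{enumerate}
\end{proof}

\section{Analysis of the Energy Difference}\label{sec:energy}

\subsection{Configurations generated by a displacement}
If $Y$ agrees with a rigid copy of $\La$ outside a bounded set, then $H(Y):=\sum_{y\in Y}V(Y-y)$ is a finite sum, and $H(Y)\gtrsim D(Y)$ by (V1) and (V4).

\begin{lemma}\label{lem:upper}
If $Y$ agrees with a translate of $Q^T\La$ outside a bounded set, then $H(Y)\lesssim\sum_{y\in Y}\delta^Q(y)^2$.
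\end{lemma}

\begin{proof}
We may take $Q=I$. Call $y\in Y$ good if $\delta^I(y)$ is below a small constant. The number $N$ of other atoms satisfies $N\lesssim\sum\delta^I(y)^2$. For good $y$ and $\xi\in\La\cap B_{R_0}$, let $y_\xi$ be the atom nearest to $y+\xi$. Put $v_\xi(y)=y_\xi-y-\xi$ and $T_\xi=\sum_{y\text{ good}}v_\xi(y)$. By (V3),
\[
H(Y)=\sum_{\xi\in\Rg}f_\xi\cdot T_\xi+O\Big(\sum_y\delta^I(y)^2\Big).
\]
Suppose $\xi,\xi',\xi+\xi'\in B_{R_0}$. If $y$ and $y_\xi$ are good, then $v_{\xi+\xi'}(y)=v_\xi(y)+v_{\xi'}(y_\xi)$. The map $y\mapsto y_\xi$ is a bijection of the good atoms, up to $O(N)$ exceptions. Hence $T_{\xi+\xi'}=T_\xi+T_{\xi'}+O(N)$. It follows that $T_\xi=M\xi+O(N)$ on $\Rg$, where $Ma_j=T_{a_j}$. Finally $\sum f_\xi\cdot M\xi=0$ by (V3).
\end{proof}

Let $v:\Z^3\to\R^3/\La$ be constant outside a bounded set. Let $|Dv|(z)$ be the largest distance from $v(z)$ to the values at the six neighbours of $z$. Put
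\[
L_z:=Q^T(\La-v(z)),\qquad P_v:=\bigcup_{z\in\Z^3}L_z\cap B_2(z),
\]
and let $Y_v$ be a maximal $h$-separated subset of $P_v$. Suppose that $|Dv|\le\eps$ on $B_{3R_0}(z)$, with $\eps$ small. Then near $z$ the set $P_v$ consists of clusters of diameter $O(\eps)$, one at each point of $L_z$, and $Y_v$ contains exactly one point of each cluster. So $Y_v$ is $C\eps$-close to $L_z$ on $B_{2R_0+1}(z)$. Lemma \ref{lem:upper} now gives
\begin{equation}\label{eq:Yv}
H(Y_v)\lesssim\sum_z|Dv|(z)^2 .
\end{equation}

\subsection{A comparison estimate}
We extend the phases from a surface by averaging, and project the result to the circle from a random centre. The projection is the device of Hardt, Kinderlehrer and Lin \cite{HKL}. Related logarithmic bounds for the Ginzburg--Landau energy are proved in \cite{BBM}.

\begin{proposition}\label{prop:compare}
Let $X$ be minimal in a cube $W$ whose side $s$ is sufficiently large. Let $Q\in\SO$ and $\mu:=s(\fint_Wm_Q^p)^{1/p}$.
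\begin{enumerate}
\item[(a)] We have $E(\frac14W)\lesssim1+\mu s+\min\{\mu,\mu^{7/3}\}\,s\log s$.
\item[(b)] Consider a sequence of such data with $W=W_s$, $s\to\infty$ and $\mu$ bounded. Suppose that there is $f\in W^{1,p}(W_1;\R^3)$ such that $\psi_j(s\,\cdot)\to\exp(2\pi\ii\,k_j\cdot f)$ in $L^1(W_1)$ for $j=1,2,3$. Then $E(\frac14W)=o(s\log s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We centre $W$ at $0$ and write $m=m_Q$.

\emph{Step 1: extension.} Choose $t$ uniformly at random in $[s/3,s/2]$. For $z\in\Z^3\cap\frac45W$ put
\[
\rho(z)=1+\tfrac1{100}\dist(z,\partial W_t),\qquad
\bar m(z)=\Big(\fint_{B_{4\rho(z)}(z)}m^p\Big)^{1/p},\qquad
\nu(z)=\min\{\bar m(z),1/\rho(z)\}.
\]
Let $\tilde\psi_j(z)$ be the mean of $\psi_j$ over $B_{\rho(z)}(z)$. By \eqref{eq:phases}, the bound $|\psi_j|\le1$ and Poincar\'e's inequality,
\[
|D\tilde\psi_j|\lesssim\nu,\qquad 1-|\tilde\psi_j|\lesssim\rho\,\bar m .
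\]
For the same reasons there are unit complex numbers $\kappa_j$ with $\fint_W|\psi_j-\kappa_j|\lesssim\mu$. Take a cut-off $\lambda$ equal to $1$ on $\frac58W$ and to $0$ outside $\frac34W$, with $|\nabla\lambda|\lesssim1/s$. Define $U_j=\lambda\tilde\psi_j+(1-\lambda)\kappa_j$ on $\Z^3$. Where $\lambda<1$ we have $\rho\gtrsim s$ and $|\tilde\psi_j-\kappa_j|\lesssim\min\{1,\mu\}$. Thus the cut-off contributes $O(\mu s)$ to $\sum|DU_j|^2$.

Let $r\le s$ be a power of two. For fixed $z$, the event $r\le\rho(z)<2r$ has probability $O(r/s)$. Since $\nu^2\le\bar m^p\rho^{p-2}$ and $\int_Wm^p=\mu^ps^{3-p}$,
\[
\mathbb E\sum_{r\le\rho(z)<2r}\nu(z)^2\lesssim s\min\big\{\mu^p(r/s)^{p-1},\,s/r\big\}.
\]
We sum over $r$. For any given $\eta>0$, with probability at least $\frac12$,
\begin{equation}\label{eq:nu}
\sum_z\nu^2+\sum_{z,j}|DU_j|^2\lesssim\mu s,\qquad
\sum_{\rho(z)\le\eta s}\nu^2\lesssim\mu^p\eta^{p-1}s .
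\end{equation}

\emph{Step 2: projection.} Let $\vartheta:[0,1]\to[0,1]$ be Lipschitz, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,1]$. For $c\in\C$ with $|c|\le\frac14$ put
\[
\Pi_c(U)=\frac{U-\vartheta(|U|)c}{|U-\vartheta(|U|)c|},\qquad\text{so that}\qquad
|\Pi_c(U)-\Pi_c(U')|\lesssim\min\Big\{1,\frac{|U-U'|}{|U-c|}\Big\}.
\]
The mean over $c$ of the square of this bound is $O(|U-U'|^2\log s+s^{-3})$. Call $z$ \emph{weak} if $|U_j(z)|<\frac34$ for some $j$. For suitable $c_j$, the map $v:\Z^3\to\R^3/\La$ defined by $\exp(2\pi\ii\,k_j\cdot v)=\Pi_{c_j}(U_j)$ satisfies
\begin{equation}\label{eq:Dv}
\sum_z|Dv|^2\lesssim1+\mu s+\log s\sum_{z\text{ weak}}\sum_j|DU_j|^2 .
\end{equation}
The last sum is $O(\mu s)$ by \eqref{eq:nu}.

For small $\mu$ we improve this bound. A weak point then has $\lambda=1$ and $\rho\bar m\gtrsim1$. If also $r\le\rho(z)<2r$, then $\int_{W\cap B_{8r}(z)}m^p\gtrsim r^{3-p}$. The points with this last property, which does not involve $t$, are covered by $O(\mu^p(s/r)^{3-p})$ balls of radius $O(r)$. Hence the probability that a weak point with $r\le\rho<2r$ exists is $O(\mu^p(s/r)^{2-p})$. Take $\eta=C\mu^{p/(2-p)}=C\mu^{7/3}$ with $C$ large. With probability at least $\frac34$, all weak points have $\rho\le\eta s$. We can therefore choose $t$ so that the last sum in \eqref{eq:Dv} is $O(\mu^p\eta^{p-1}s)=O(\mu^{7/3}s)$.

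\emph{Step 3: the competitor.} Suppose that $\dist(z,\partial W_t)\le2R_0$ and that $\nu(z)$ is small. There is $y\in B_{\rho(z)}(z)$ with $m(y)+\sum_j|\psi_j(y)-U_j(z)|\lesssim\nu(z)$. Then $u(y)=v(z)+O(\nu(z))$. By Lemma \ref{lem:charts}(b), $X$ is $C\nu(z)$-close to $L_z$ on $B_{R_0}(z)$.

Let $T$ be the set of atoms of $X$ within distance $R_0+1$ of $\partial W_t$. Let $Y\supset T$ be a maximal $h$-separated subset of
\[
T\cup\{x\in P_v:\dist(x,\partial W_t)>R_0\}.
\]
The cluster argument leading to \eqref{eq:Yv} gives $H(Y)\lesssim\sum|Dv|^2+\sum\nu^2$. Moreover $Y=X$ within distance $R_0$ of $\partial W_t$. Hence
\[
X'=(Y\cap W_t)\cup(X\setminus W_t),\qquad Y'=(X\cap W_t)\cup(Y\setminus W_t)
\]
are configurations, and $H(Y)-H(Y')=H(X';X)\ge0$ by finite range and minimality. Since $Y'$ is a compact perturbation of a perfect lattice, (V4) yields
\[
E(\tfrac14W)\lesssim D(Y')\lesssim H(Y')\le H(Y).
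\]
This proves (a).

\emph{Step 4: proof of} (b). Fix a small $\eta$ and a smooth $g$ with $\|g-f\|_{W^{1,p}}\le\eta^4$. Carry out Step 1 and the projection with $\kappa_j=1$, replacing $\psi_j$ by $\psi_j\exp(-2\pi\ii\,k_j\cdot g(\cdot/s))$ and $m$ by $m+s^{-1}|\nabla g|(\cdot/s)$. The new value of $\mu$ is bounded independently of $\eta$, and the cut-off contributes $O(s)$. For large $s$ the new phases differ from $1$ by $O(\eta^4)$ in mean over $W$. Their averages over balls of radius at least $\eta s$ are thus $1+O(\eta)$, and all weak points have $\rho\le\eta s$. Add $\lambda\,g(\cdot/s)$ to the resulting map $v$ and apply Step 3. We obtain
\[
E(\tfrac14W)\le C_\eta s+C\eta^{p-1}s\log s
\]
with $C$ independent of $\eta$. As $\eta$ is arbitrary, (b) follows.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

For a cube $W$ of side $w$ we use the two quantities
\[
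\theta(W):=\frac{E(W)}w,\qquad
\osc(W):=w\Big(\fint_W\big(|\omega-\omega_W|+\sqrt e\,\big)^p\Big)^{1/p}.
\]
If $W'\subset W$ is a cube of side $w'$, then
\begin{equation}\label{eq:sub}
|\omega_{W'}-\omega_W|\le(w/w')^{15/7}\osc(W)/w .
\end{equation}
By Lemma \ref{lem:charts}(a), $\omega$ is everywhere within $C\sqrt e$ of $\Phi(\SO)\cup\{0\}$. Since $|\Phi(I)|\ge1$, it follows that
\begin{equation}\label{eq:bestQ}
|\omega_W-\Phi(I)|\le\tfrac12\quad\Longrightarrow\quad
w\Big(\fint_Wm_Q^p\Big)^{1/p}\lesssim\osc(W)\ \text{ for some }Q\in\SO.
\end{equation}

\subsection{An elementary rigidity estimate}
The rigidity theorem of \cite{FJM} has been extended to incompatible fields in \cite{MSZ,LL,CG}. Here $F$ is defined only up to the point group, and we need a version which does not require a choice of branch. It has a short direct proof, because $e$ also controls $|\nabla F|^2$.

\begin{lemma}\label{lem:identity}
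Let $\Xi$ and $\Psi$ be smooth $G$-invariant functions on $\Nb$, and let $n\in\{1,2\}$. Then
\[
\chi^n\,\Xi(F)\,\nabla[\Psi(F)]=\Div M+N,\qquad |M|\lesssim\chi|D\Psi(F)|\sqrt e,\qquad|N|\lesssim e,
\]
with constants depending on $\Xi$ and $\Psi$.
\end{lemma}

\begin{proof}
The strain $S=\frac12(F^TF-I)$ does not depend on the chart, and $|S|\lesssim\sqrt e$. Christoffel's formula gives
\[
\partial_j\partial_k\varphi=\sum_l(\partial_jS_{kl}+\partial_kS_{jl}-\partial_lS_{jk})\,F^{-T}\mathbf e_l .
\]
So each component of the left-hand side of the claimed identity is a sum of terms $\pm\chi^nT_{kl}(F)\,\partial S$. Here $\partial S$ is a first derivative of an entry of $S$, and
\[
T_{kl}(F)=\Xi(F)\,D\Psi(F)[F^{-T}\mathbf e_l\otimes\mathbf e_k].
\]
The function $T_{kl}$ is $G$-invariant, because $(gF)^{-T}=gF^{-T}$ for $g\in G$. Thus $\chi^nT_{kl}(F)S$ is smooth and single valued on $\R^3$. We apply the product rule, and note that $|\nabla(\chi^nT_{kl}(F))|\,|S|\lesssim e$ by Lemma \ref{lem:charts}(a).
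\end{proof}

Since $|\nabla\chi|\lesssim e$, we obtain in particular
\begin{equation}\label{eq:gradomega}
\nabla\omega=\Div M+N,\qquad|M|\lesssim\sqrt e,\qquad|N|\lesssim e .
\end{equation}

\begin{lemma}\label{lem:rigid}
Every cube satisfies $\osc(W)\lesssim\sqrt{\theta(W)}+\theta(W)$.
\end{lemma}

\begin{proof}
Rescale $W$ to the unit cube and multiply $\omega$ by $w$. Then \eqref{eq:gradomega} becomes
\begin{equation}\label{eq:scaled}
\nabla\hat\omega=\Div\hat M+\hat N,\qquad\|\hat M\|_2\lesssim\sqrt\theta,\qquad\|\hat N\|_1\lesssim\theta .
\end{equation}
On the unit cube, Ne\v cas' inequality states that $\|f-f_{W_1}\|_p\lesssim\|\nabla f\|_{W^{-1,p}}$; it is dual to \cite[Theorem III.3.1]{Ga}. Since $p<\frac32$, $L^1$ embeds compactly in $W^{-1,p}$. This bounds the oscillation of $\omega$, and H\"older's inequality bounds the term $\sqrt e$.
\end{proof}

\begin{lemma}\label{lem:core}
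There are $c_1\in(0,\frac14]$ and $w_0$ with the following property. Let $W$ have side $w\ge w_0$, and let $|\omega_W-\Phi(I)|\le c_1$. Then $\Co\cap\frac12W$ is covered by cubes of sides $t_i\ge1$ with $\sum t_i^{3/2}\lesssim E(W)$. In particular, $E(W)\gtrsim w$ if a continuum in $\Co$ joins the centre of $W$ to $\partial W$.
\end{lemma}

\begin{proof}
If $E(W)\ge c_1w^{3/2}$, we use $W$ itself. Otherwise, let $y\in\frac12W$, and suppose that $E(W_t(y))\le c_1t^{3/2}$ for all $t=2^{-i}w\ge1$ with $i\ge1$. By Lemma \ref{lem:rigid} and \eqref{eq:sub}, the means of $\omega$ over consecutive cubes in the sequence $W,W_{w/2}(y),W_{w/4}(y),\dots$ differ by $O(\sqrt{c_1/t})$. On the smallest cube, $|\nabla\omega|+\sqrt e\lesssim\sqrt{c_1}$. Hence $m_I(y)\lesssim\sqrt{c_1}$, and $y\notin\Co$ by \eqref{eq:misfit} if $c_1$ is small.

So every point of $\Co\cap\frac12W$ is the centre of a cube in $W$ with $E>c_1t^{3/2}$. Vitali's covering lemma gives the first claim. For the second, the continuum contains a subcontinuum in $\frac12W$ joining the centre to $\partial(\frac12W)$, so $\sum t_i\ge w/4$.
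\end{proof}

\subsection{Rigidity at bounded energy per unit length}\label{sec:blow}
The term $\theta$ in Lemma \ref{lem:rigid} accounts for lattice rotations produced by dislocations. We now remove it when $\theta$ is bounded and the cube is large.

Consider a sequence of configurations, cubes $W_w$ with $w\to\infty$, and rotations $Q_w\to Q$, such that $w(\fint_{W_w}m_{Q_w}^p)^{1/p}$ is bounded. As the misfit is bounded and $1<p<2$,
\begin{equation}\label{eq:quadratic}
w\fint_{W_w}m_{Q_w}^2\lesssim w^{1-p}\to0 ,
\end{equation}
with a constant depending on the sequence. By \eqref{eq:phases}, along a subsequence,
\begin{equation}\label{eq:blow}
\psi_j(w\,\cdot)\rightharpoonup\psi_j^\infty\ \text{ in }W^{1,p}(W_1),\qquad
w\beta(w\,\cdot)\rightharpoonup\beta^\infty\ \text{ in }L^p(W_1).
\end{equation}
The phases converge strongly in every $L^q$, $q<\infty$. Therefore $|\psi_j^\infty|=1$, and the identity in \eqref{eq:phases} holds for the limits.

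We use the following known fact. If $\psi\in W^{1,1}(W_1;S^1)$, then $\frac1{2\pi}\curl\operatorname{Im}(\overline\psi\nabla\psi)$ is the boundary of an integer rectifiable current \cite{ABO}. If it is also a finite measure, it is an integer rectifiable $1$-current, by the boundary rectifiability theorem \cite[4.2.16]{Fe}.

\begin{lemma}\label{lem:bounded}
For every $K$ there is $w(K)$ with the following property. If $W$ has side at least $w(K)$, $\theta(W)\le K$ and $|\omega_W-\Phi(I)|\le\frac12$, then
\[
\osc(W)\lesssim\sqrt{\theta(W)}+1,
\]
with a constant independent of $K$.
\end{lemma}

\begin{proof}
Take a sequence of such cubes with $w\to\infty$ and $\theta(W)\to\theta\le K$. It suffices to show that $\limsup\osc(W)\lesssim\sqrt\theta$ along a subsequence. By Lemma \ref{lem:rigid} and \eqref{eq:bestQ} we may assume \eqref{eq:quadratic} and \eqref{eq:blow}. Put $Z=Q^T\beta^\infty$ and $\bar S=\sym Z$. Since $\sym(Q_w^T\beta)=\alpha^2S+O(m_{Q_w}^2)$, we have
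\[
\|\bar S\|_2\lesssim\sqrt\theta .
\]

As $F$ is locally a gradient, each row of $\curl\beta$ is the vector product of $\nabla(\alpha^2)$ with a row of $F-Q_w$. The part containing $\nabla\chi$ is $O(e)$. To the other part we apply Lemma \ref{lem:identity}, with $\Psi=\zeta$ and with $\Xi$ an entry of $2\zeta(F)(F-Q_w)$, extended $G$-invariantly from a neighbourhood of $Q_w$. Since $\chi|D\zeta(F)|\lesssim m_{Q_w}$, we obtain
\[
\curl\beta=\Div O(m_{Q_w}^2)+O(e).
\]
By \eqref{eq:quadratic}, $\curl\beta^\infty$ is a finite measure. By the fact quoted above, it has an integrable density with respect to $\mathcal H^1$ on a countably $1$-rectifiable set $J$.

For any matrix field $Z$ with symmetric part $\bar S$ we have the identity
\begin{equation}\label{eq:korn}
\partial_jZ_{ik}=\partial_j\bar S_{ik}+\partial_k\bar S_{ij}-\partial_i\bar S_{jk}+\tau_{ijk},
\end{equation}
where $\tau$ is a linear function of $\curl Z$. Here $\tau=\tilde\tau\,\mathcal H^1|_J$, and we claim that $\tau=0$.

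At $\mathcal H^1$-almost every $x\in J$ two things hold. The measures $r^{-1}\tau(x+r\,\cdot)$ converge as $r\to0$ to $\tilde\tau(x)\mathcal H^1$ on a line $l$. Also $\int_{B_r(x)}|\bar S|^2=o(r)$, since $|\bar S|^2$ is integrable \cite[\S2.4.3]{EG}. Let $\phi$ be a smooth, compactly supported, divergence-free vector field. Test \eqref{eq:korn} with $r^{-1}\phi_j((\cdot-x)/r)$ and sum over $j$. The left-hand side gives zero. The terms with $\bar S$ are $O(r^{-1/2}\|\bar S\|_{L^2(B_r(x))})=o(1)$. Hence
\[
\sum_j\tilde\tau_{ijk}(x)\int_l\phi_j\,d\mathcal H^1=0 .
\]
The vector $\int_l\phi$ can be prescribed arbitrarily: if $\phi=\curl a$, it is the curl at the origin of the integral of $a$ in the direction of $l$. Thus $\tilde\tau(x)=0$, which proves the claim. By \eqref{eq:korn}, $\|\nabla\beta^\infty\|_{W^{-1,2}}\lesssim\sqrt\theta$.

Next, $\omega-\Phi(Q_w)=D\Phi(Q_w)[\beta]+O(m_{Q_w}^2)$. This is Taylor's formula where $\alpha=1$, and elsewhere $m_{Q_w}\gtrsim1$. So in \eqref{eq:scaled}, $\nabla\hat\omega$ converges in distributions to $\nabla(D\Phi(Q)[\beta^\infty])$. We may assume that $\hat M$ converges weakly in $L^2$. The distributional limit of $\hat N$ then has norm $O(\sqrt\theta)$ in $W^{-1,2}$. Since $\hat N$ is bounded in $L^1$, it converges strongly in $W^{-1,p}$. Hence $\limsup\|\nabla\hat\omega\|_{W^{-1,p}}\lesssim\sqrt\theta$, and Ne\v cas' inequality completes the proof.
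\end{proof}

\subsection{Rigidity near a thin set}
We next allow a large amount of energy near a set of dimension close to one. Put $\sigma:=1/30$. For a non-empty set $\Sigma$ let $r_\Sigma:=\max\{1,\dist(\cdot,\Sigma)\}$.

\begin{proposition}\label{prop:thin}
Let $\Lambda,A_1\ge1$ and $0<A\le A_1$. Let $W$ be a cube whose side $s$ is a power of two, sufficiently large in terms of $\Lambda$ and $A_1$, and let $|\omega_W-\Phi(I)|\le\frac14$. Suppose that $\Sigma\cap3W$ is covered by $\Lambda2^{(1+\sigma)k}$ cubes of side $2^{-k}s$ whenever $1\le2^k\le s$, and that
\[
\int_We\,(r_\Sigma/s)^\sigma\le\Lambda As .
\]
Then $\osc(W)\lesssim\sqrt A$, with a constant depending on $\Lambda$ but not on $A$ or $A_1$.
\end{proposition}

\begin{proof}
Starting from $W$, bisect each cube $W'$ of side greater than $1$ for which $3W'$ meets $\Sigma$. This gives a Whitney partition of $W$, in which the sides of adjacent cubes differ by a factor of at most $4$. Cubes and faces of side $2^{-k}s$ are said to have level $k$. To each common face of two Whitney cubes attach the cube with the same centre and side. It is contained in their union.

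Let $\mathcal W_k$ consist of the Whitney cubes and the attached cubes of level $k$. There are $O(2^{(1+\sigma)k})$ of them, they have bounded overlap, and $r_\Sigma\ge2^{-k}s$ on each. Hence $\sum_{\mathcal W_k}\theta(W')\lesssim A2^{(1+\sigma)k}$. By Lemma \ref{lem:rigid} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Ok}
O_k:=\sum_{W'\in\mathcal W_k}\osc(W')\lesssim(\sqrt A+A)\,2^{(1+\sigma)k}.
\end{equation}
We claim that
\begin{equation}\label{eq:weighted}
\osc(W)\lesssim\sum_k2^{-(1+2\sigma)k}O_k .
\end{equation}

Rescale $W$ to the unit cube, and give faces of level $k$ the weight $2^{-2\sigma k}$. Let $U$ be a union of Whitney cubes with $0<|U|\le\frac12$. Its relative perimeter is at least $c|U|^{2/3}$. The faces of level greater than $k$ have total area $O(2^{-(1-\sigma)k})$. This is at most $\frac c2|U|^{2/3}$ for some $k$ with $2^{-(1-\sigma)k}\gtrsim|U|^{2/3}$. The weighted perimeter of $U$ is therefore at least a constant times
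\[
2^{-2\sigma k}|U|^{2/3}\gtrsim|U|^{\frac23\cdot\frac{1+\sigma}{1-\sigma}}=|U|^{62/87}\ge|U|^{1/p}.
\]
Apply this to the level sets of a function which is constant on Whitney cubes. The coarea formula and Minkowski's inequality show that its $L^p$ distance from its median is bounded by its weighted total variation.

Now let $f$ be the rescaling of $s\omega$, and let $\bar f$ equal the mean of $f$ on each Whitney cube. A face of level $k$ has area $4^{-k}$. The jump of $\bar f$ across it is at most $C2^k$ times the sum of $\osc$ over the two adjacent cubes and the attached cube. So the weighted total variation of $\bar f$ is bounded by the right-hand side of \eqref{eq:weighted}. Also
\[
\|f-\bar f\|_p+\|s\sqrt e\|_p\lesssim\sum_k2^{-(3/p-1)k}O_k,
\]
and $3/p-1=\frac87>1+2\sigma$. This proves \eqref{eq:weighted}.

From \eqref{eq:Ok} and \eqref{eq:weighted} we get $\osc(W)\lesssim\sqrt A+A$, which suffices if $A\le1$. If $A>1$, choose $k_0$ with $2^{-\sigma k_0}A_1\le1$. For cubes in $\mathcal W_k$ with $k\le k_0$, $\theta$ is bounded in terms of $\Lambda$ and $A_1$. By \eqref{eq:sub}, their means are within $\frac12$ of $\Phi(I)$ when $s$ is large. Lemma \ref{lem:bounded} applies to them, and gives $O_k\lesssim\sqrt A\,2^{(1+\sigma)k}$ for $k\le k_0$. The levels $k>k_0$ contribute $O(2^{-\sigma k_0}A)=O(1)$ to \eqref{eq:weighted}.
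\end{proof}

\subsection{Passing to a smaller scale}
Enlarge $w_0$ so that $2w_0^{-1/10}\le c_1$.

\begin{definition}[Threaded cube]
A cube $W=W_r(x)$, where $r\ge w_0$ is a power of two, is \emph{threaded} for $X$ if $X$ is minimal in $W$, $|\omega_W-\Phi(I)|\le r^{-1/10}$, and a continuum in $\Co$ joins $x$ to $\partial W$.
\end{definition}

\begin{proposition}\label{prop:descent}
For every $A_1\ge1$ there is $r_*(A_1)$ with the following property. Let $W=W_r(x)$ be threaded, with $r\ge r_*$ and $E(W)\le Ar\log r$, where $A\le A_1$. Then there are a power of two $s\in[r^{3/4},r^{7/8}]$ and a point $x'\in\frac12W$, joined to $x$ by a continuum in $\Co$, such that $W_{s/4}(x')$ is threaded and
\begin{align}
\osc(W_s(x'))&\lesssim\sqrt A,\label{eq:d1}\\
E(W_t(x'))&\le40\,At\log r\qquad\text{for }s\le t\le r/2,\label{eq:d2}\\
E(W_{s/4}(x'))&\le C_0\min\{A^{1/2},A^{7/6}\}\,\tfrac s4\log\tfrac s4 .\label{eq:d3}
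\end{align}
The constants are independent of $A$ and $A_1$.
\end{proposition}

\begin{proof}
Put $\Theta=A\log r$ and $a=r^{2/3}$. Lemma \ref{lem:core} gives $\Theta\gtrsim1$. By Lemma \ref{lem:rigid} and \eqref{eq:sub}, every cube $W'\subset W$ of side at least $a$ satisfies
\begin{equation}\label{eq:oriented}
|\omega_{W'}-\Phi(I)|\le r^{-1/10}+C\Theta r^{-2/7}\le2r^{-1/10}.
\end{equation}

\emph{The set $\Sigma$.} Let $\Gamma\subset\Co\cap\frac12W$ be a continuum joining $x$ to $\partial(\frac12W)$. Each of its points is joined to $\partial W$ within $\Co$. By Lemma \ref{lem:core},
\begin{equation}\label{eq:lowdens}
E(W_t(y))\gtrsim t\qquad\text{for }y\in\Gamma,\ a\le t\le r/2 .
\end{equation}
Let $\Gamma'$ be the set of $y\in\Gamma$ for which $E(W_t(y))\le40\Theta t$ for all these $t$. By Vitali's lemma, $\Gamma\setminus\Gamma'$ is covered by cubes whose sides sum to at most $r/8$. Some coordinate projection of $\Gamma$ is an interval of length at least $r/4$. So the sides of any family of cubes covering $\Gamma'$ sum to at least $r/8$.

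Let $\Sigma$ be a maximal $a$-separated subset of $\Gamma'$, and let $n_j$ be the number of half-open dyadic cubes of side $2^j$ which meet $\Sigma$. By \eqref{eq:lowdens} and the last remark,
\begin{equation}\label{eq:nj}
2^jn_j\lesssim\Theta r\quad(1\le2^j\le r/2),\qquad 2^jn_j\gtrsim r\quad(2^j\ge a).
\end{equation}
For $2^j<a$, the first bound follows from $\#\Sigma\lesssim\Theta r/a$.

\emph{The scale $s$.} We count record times, as in Pliss' lemma \cite{Pl}. Put $q_j=\log_2n_j+(1+\frac\sigma2)j$, and call $j$ a record if $q_j\ge q_i$ for all $0\le i\le j$. The running maximum of $q_j$ increases only at records, and then by at most $1+\frac\sigma2$. By \eqref{eq:nj}, as $2^j$ passes from $r^{3/4}$ to $r^{7/8}$, it increases by at least $\frac\sigma{16}\log_2r-\log_2(C\Theta)$. For $r\ge r_*$ this range thus contains at least $c\log r$ records, with $c$ an absolute constant. On the other hand,
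\[
\sum_j\int_{W\cap\{r_\Sigma\le2^j\}}e\,(r_\Sigma/2^j)^\sigma\lesssim E(W)\le Ar\log r .
\]
Hence there is $s=2^j\in[r^{3/4},r^{7/8}]$ with
\begin{equation}\label{eq:goodscale}
n_{j-k}\le2^{(1+\sigma/2)k}n_j\quad(0\le k\le j),\qquad
\int_{W\cap\{r_\Sigma\le s\}}e\,(r_\Sigma/s)^\sigma\lesssim Ar .
\end{equation}

\emph{The point $x'$.} Choose one point of $\Sigma$ in each of the $n_j\gtrsim r/s$ dyadic cubes of side $s$ which meet $\Sigma$. For a chosen point $y$, let $N_k(y)$ be the number of dyadic cubes of side $2^{-k}s$ meeting $\Sigma\cap W_{3s}(y)$. The cubes $W_{5s}(y)$ have bounded overlap. By \eqref{eq:goodscale}, the average over the chosen points of
\[
\sum_{k=0}^j2^{-(1+\sigma)k}N_k(y)+\frac1{As}\int_{W_s(y)}e\,(r_\Sigma/s)^\sigma
\]
is at most a constant $\Lambda$ independent of $A$ and $A_1$. Let $x'$ be a chosen point at which this expression is at most $\Lambda$.

Proposition \ref{prop:thin} gives \eqref{eq:d1}, and \eqref{eq:d2} holds since $x'\in\Gamma'$. The cube $W_{s/4}(x')$ is threaded by \eqref{eq:oriented}, because $2r^{-1/10}\le(s/4)^{-1/10}$. Finally, \eqref{eq:bestQ} and Proposition \ref{prop:compare}(a) give
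\[
E(W_{s/4}(x'))\lesssim1+A^{1/2}s+\min\{A^{1/2},A^{7/6}\}\,s\log s .
\]
Since $A\log s\gtrsim\Theta\gtrsim1$, the last term dominates, which proves \eqref{eq:d3}.
\end{proof}

\subsection{A logarithmic lower bound}
The case of small $A$ shows that a minimiser cannot contain a line defect whose energy is merely proportional to its length.

\begin{proposition}\label{prop:lower}
There is $A_-\in(0,1)$ such that every threaded cube of side $r$ satisfies $E(W)\ge A_-r\log r$.
\end{proposition}

\begin{proof}
Take $A_-$ so small that $C_0A_-^{7/6}<A_-$. Suppose that the claim fails, and choose a counterexample with the least possible side $r$. By Lemma \ref{lem:core}, $A_-\log r\gtrsim1$. So $r\ge r_*(1)$ if $A_-$ is small. Proposition \ref{prop:descent} then gives a smaller counterexample.
\end{proof}

\subsection{A pinned dislocation}
To start the descent we need a line which passes through the interior of the region of minimisation. We prevent it from escaping to the boundary by minimising in thin slabs.

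\begin{lemma}\label{lem:start}
There is $A_0$ such that, for arbitrarily large $r$, some configuration has a threaded cube of side $r$ with $E(W)\le A_0r\log r$.
\end{lemma}

\begin{proof}
Fix a smooth $\Psi:\R^3\to\C$ which equals $y_1+\ii y_2$ on $[-1,1]^3$, equals $1$ outside a ball, and has $0$ as a regular value. Its zero set is a compact smooth curve. Let $r=2^{3n}$ and $L=2^{4n}$ with $n$ large. Define $v(z)=\frac{a_1}{2\pi}\arg\Psi(z/L)$, with arbitrary values at zeros. Then $\sum|Dv|^2\lesssim L\log L$. By \eqref{eq:Yv} with $Q=I$, $H(Y_v)\lesssim L\log L$.

Let $K$ be the union of the slabs
\[
K_j=[-L/2,L/2]^2\times[(4j-1)r,(4j+1)r],\qquad|j|\le L/(10r).
\]
By compactness and continuity, $H$ has a minimiser $X$ among the configurations which agree with $Y_v$ outside $K$. By (V4), $E(\R^3)\lesssim L\log L$. Fix $j$ such that the layer $\{|y_3-4jr|\le3r\}$ has $E\lesssim r\log L$.

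Apply Lemma \ref{lem:rigid} and \eqref{eq:sub} in a cube of side $CL$ which reaches well into the region where $X=\La$. We find that every cube $W'\subset[-L,L]^3$ of side $r$ satisfies
\[
|\omega_{W'}-\Phi(I)|\le C(L/r)^{15/7}L^{-1}\log L\le r^{-1/10}.
\]

Consider the box $[-3L/4,3L/4]^2\times[(4j-2)r,(4j+2)r]$. Its boundary is at distance at least $r$ from $K$. On that boundary, outside a bounded distance from the $y_3$-axis, $\psi_1$ is within $\frac12$ of $(y_1+\ii y_2)/|y_1+\ii y_2|$. In particular $\psi_1$ has degree one on the boundary of each horizontal section. By the Leray--Schauder continuation principle \cite{LS}, a continuum of zeros of $\psi_1$ joins the bottom of the box to the top. It lies in $\Co$ and starts near the axis.

This continuum stays within distance $L/4$ of the axis. Otherwise there would be at least $cL/r$ disjoint cubes of side $r$ centred on it. Lemma \ref{lem:core} would then give $E\gtrsim L$ in our layer, whereas $r\log L=o(L)$. So the continuum meets the plane $y_3=4jr$ at a point $x$ with $W_r(x)\subset K_j$. This cube is threaded, and $E(W_r(x))\lesssim r\log r$.
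\end{proof}

\subsection{Existence of the equilibrium}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Step 1: descent.} Fix $A\ge\max\{1,A_0,C_0^2\}$, and let $r_*=r_*(A)$, enlarged if necessary. Take a configuration and a cube $W_{r_0}(x_0)$ from Lemma \ref{lem:start}. By \eqref{eq:d3} we can apply Proposition \ref{prop:descent} repeatedly with the same $A$. We obtain threaded cubes $W_{r_k}(x_k)$, $0\le k\le N$, with
\[
r_k^{1/2}\le r_{k+1}\le r_k/16,\qquad r_N<r_* .
\]
Translate so that $x_N=0$. Then $|x_k|_\infty\le\sum_{i\ge k}r_i/4\le r_k/3$. The configuration is therefore minimal in $W_{r_0/4}$, and a continuum in $\Co$ joins $0$ to $\partial W_{r_0/4}$.

If $r_{k+1}/4<t\le r_k/4$, then $W_t\subset W_{t+4r_{k+1}}(x_{k+1})$. So \eqref{eq:d2} gives
\begin{equation}\label{eq:f1}
D(X;W_t)\lesssim E(W_t)\lesssim t\log t\qquad\text{for }r_*\le t\le r_0/4 .
\end{equation}
By Lemma \ref{lem:rigid} and \eqref{eq:sub}, $|\omega_{W_{t/2}}-\omega_{W_t}|\lesssim t^{-1}\log t$ in this range. Summing from the top scale, where \eqref{eq:oriented} applies, and using \eqref{eq:misfit}, we obtain
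\begin{equation}\label{eq:f2}
\fint_{W_t}\delta^I\lesssim\frac{\log t}t+r_0^{-1/10}.
\end{equation}
For $k\ge1$ we have $W_{2r_k}\subset W_{4r_k}(x_k)$. By \eqref{eq:d1}, \eqref{eq:bestQ} and \eqref{eq:misfit}, there are rotations $Q_k$ with
\begin{equation}\label{eq:f3}
\Big(\fint_{W_{2r_k}}(\delta^{Q_k})^p\Big)^{1/p}\lesssim\frac1{r_k}.
\end{equation}
Every interval $[t,t^2]$ with $r_*\le t\le r_1$ contains one of these scales $r_k$. None of the constants depends on $r_0$.

\emph{Step 2: the limit.} Let $r_0\to\infty$ along a sequence for which the translated configurations $X_n$ converge to some $X$. By (V2), the atoms of $X$ are at mutual distances at least $h'>h$.

Let $Y\in\X$ agree with $X$ outside a bounded set. Choose a much larger cube $W$ with no atom of $X$ on its boundary. For large $n$, $Y_n=(Y\cap W)\cup(X_n\setminus W)$ belongs to $\X$. By (V1),
\[
H(Y;X)=\lim H(Y_n;X_n)\ge0 .
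\]
So $X$ is a globally stable equilibrium.

Hausdorff limits of continua are continua, and $\delta^I$ is continuous. Hence for each $t$ a continuum in the core of $X$ joins $0$ to $\partial W_t$, which proves (i). The upper bounds in (ii) follow from \eqref{eq:f1} and \eqref{eq:f2}. Together with \eqref{eq:misfit}, they show that $W_r$ is threaded for $X$ whenever $r$ is a large power of two. Proposition \ref{prop:lower} gives the lower bound in (ii).

\emph{Step 3: the Burgers vector.} Pass to the limit in \eqref{eq:f3} and use \eqref{eq:misfit}. We find powers of two $s_n\to\infty$ and rotations $Q_n$ such that, for the configuration $X$,
\[
s_n\Big(\fint_{W_{s_n}}m_{Q_n}^p\Big)^{1/p}\lesssim1 .
\]
By (ii), after multiplying by elements of $G$, we have $Q_n\to I$. Extract limits $\psi_j^\infty$ and $\beta^\infty$ as in \eqref{eq:blow}.

Suppose that $\curl\beta^\infty=0$. Then $\beta^\infty=\nabla f$ with $f\in W^{1,p}(W_1;\R^3)$. After adding a constant to $f$, we have $\psi_j^\infty=\exp(2\pi\ii\,k_j\cdot f)$. Proposition \ref{prop:compare}(b) gives $E(W_{s_n/4})=o(s_n\log s_n)$, contradicting Proposition \ref{prop:lower}.

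Thus $\curl\beta^\infty\ne0$. There are therefore a square loop $\gamma$ centred at $0$ and a set $P\subset W_1$ of translations, keeping $\gamma$ inside $W_1$, such that $\int_P(\oint_{y+\gamma}\beta^\infty)\,dy\neq0$. The circulations
\[
b_n(y):=\oint_{s_n(y+\gamma)}\beta,
\]
with $\beta$ taken relative to $Q_n$, converge weakly in $L^p(P)$ to $\oint_{y+\gamma}\beta^\infty$. They are bounded in $L^p$, and bounded away from zero in $L^1$. So for suitable $c$ and $C$, and large $n$, the set where $0<|b_n|\le C$ has measure at least $c$.

By Lemma \ref{lem:core}, $\Co\cap W_{s_n}$ is covered by cubes with $\sum t_i^2\lesssim(s_n\log s_n)^{4/3}$. The set of $y$ for which $s_n(y+\gamma)$ meets the core thus has measure $O(\sum t_i^2/s_n^2)=o(1)$. For the other $y$, and large $n$, $\alpha=1$ on the loop and $b_n(y)\in\La$ is its Burgers vector. There are finitely many lattice vectors of length at most $C$. Passing to a subsequence, we obtain (iii).
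\end{proof}

\section{Conclusion}

We have shown that the existence of a globally stable dislocation line in three dimensions follows from non-degenerate crystallisation. The proof uses neither the solution of linear elasticity nor the value of the line tension, and it requires no information about the structure of the core.

The method also has limits. It does not prescribe the Burgers vector, and it does not show that the line is straight or periodic. It would be interesting to determine which Burgers vectors and directions occur in ground states, and when these states satisfy the strong stability condition of \cite{EOS}. It would also be desirable to treat potentials of infinite range, and to verify (V4) for the empirical potentials used in simulations.

\appendix
\section{Charts and Examples: Proofs}\label{app}

\subsection{Proof of Lemma \ref{lem:charts}}\label{app:charts}
We begin with a matching property. Let $g,g'$ be rigid motions such that $g^{-1}\La$ and $g'^{-1}\La$ are $\eps$-close on $B_{3\ell}(y)$, with $\eps$ small. Then there is a unique symmetry $\varsigma$ with $|g-\varsigma g'|\lesssim\eps$ on that ball.

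To see this, take a point of $g^{-1}\La$ in $B_\ell(y)$ and its three translates by the basis vectors. The corresponding points of $g'^{-1}\La$ determine vectors $a_j'\in\La$ whose Gram matrix is within $O(\eps)$ of that of the $a_j$. By discreteness the two Gram matrices are equal. So $a_j\mapsto a_j'$ is an isometry of $\La$ into itself, hence onto itself. It is close to a rotation, so it belongs to $G$. This gives $\varsigma$. Uniqueness holds because the group of symmetries is discrete.

Call an atom $x$ \emph{regular} if $\delta(x)\le\eps_0$, where $\eps_0$ is small. Choose a rigid motion $g_x$ such that $g_x^{-1}\La$ attains $\delta(x)$. Every point within $R_0-\ell$ of a regular atom is within $\ell+\eps_0$ of some atom. We can therefore apply the matching property along chains of atoms. For any fixed $R$, it shows that $X$ is $\eps$-close to $g_x^{-1}\La$ on $B_R(x)$, with
\begin{equation}\label{eq:chain}
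\eps\le C_R\max\{\delta(x'):x'\in X\cap B_{R+2\ell}(x)\}.
\end{equation}
This is trivial if the maximum is not small. In particular, the values of $D(X)$ for different $R_0$ are comparable.

Let $\Omega$ be the set of $y$ such that $\dist(y,X)<2\ell$ and all atoms in $B_{4\ell}(y)$ are regular. Given $y\in\Omega$, compose the maps $g_x$, $x\in X\cap B_{4\ell}(y)$, with symmetries so that they match on $B_{3\ell}(y)$. This choice is unique up to one common symmetry. Near $y$ define
\[
\varphi=\sum_x\eta(\cdot-x)\,g_x\Big/\sum_x\eta(\cdot-x),
\]
where $\eta\ge0$ is smooth, equals $1$ on $B_{2\ell}$, and is supported in $B_{3\ell}$. For each of these atoms $x$, the difference $\varphi-g_x$ and its first two derivatives are bounded at $y$ by $C\max\{\delta(x'):x'\in X\cap B_{4\ell}(y)\}$. This gives the bounds on $F$ in (a). Together with \eqref{eq:chain} it gives (b).

Points of $\Omega$ are in fact within $\ell+\eps_0$ of $X$. Hence every point of $\partial\Omega$ is within $4\ell$ of an atom which is not regular. Let $\chi$ be a mollification, at scale $1$, of the indicator function of $\{y\in\Omega:\dist(y,\partial\Omega)>2\}$. It is locally equal to $0$ or $1$, except within $4\ell+3$ of such an atom, where $e\ge\eps_0^2$. This completes (a).

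If $\delta^Q(y)$ is small, all atoms in $B_{R_0}(y)$ have $\delta\le\delta^Q(y)$, so $\chi(y)=1$. The matching property, applied to $g_x$ and to the translate of $Q^T\La$, gives the rest of (c).\qed

\subsection{A potential with pair and bond angle terms}\label{app:example}
Let $\La=\Z^3$, $h=0.5$ and $h'=0.6$. Choose smooth functions $f,g,q\ge0$ on $[0,\infty)$ as follows. The function $f$ is supported in $(0.9,1.1)$ and has a unique, non-degenerate maximum $f(1)=1$. The functions $g$ and $q$ are positive exactly on $[0,1.3)$ and $[0,0.8)$ respectively. With $\vartheta_{xx'}$ the angle between $x$ and $x'$, put
\[
V(X)=6+\sum_x\big(Kq(|x|)-f(|x|)\big)+K\sum_{x\ne x'}g(|x|)g(|x'|)\cos^2\vartheta_{xx'}\,(1+\cos\vartheta_{xx'}),
\]
where the sums run over $X\setminus\{0\}$ and $K$ is large. Assumption (V1) is clear. Deleting an atom loses a bounded amount of attraction and increases none of the terms containing $K$, so (V2) holds.

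No seven directions have all their mutual angles in $\{\pi/2,\pi\}$. By compactness, $V\ge0$ for large $K$. Equality holds exactly when the other atoms at distance less than $1.3$ form a regular octahedron of radius $1$. In particular (V3) holds with $f_\xi=0$.

Suppose that all site energies vanish in a large ball around an atom. If the octahedra of two neighbours were twisted about their common bond by $t\in(0,\pi/4]$, there would be two atoms at distance $(1+4\sin^2\frac t2)^{1/2}\in(1,1.3)$. This is excluded, so the configuration is locally a copy of $\Z^3$.

Next let $u$ be a displacement of a lattice cube on which the Hessians of the site energies vanish. Writing $D_i$ for finite differences, we have $D_iu_i=0$, $D_i^2u=0$ and $D_iu_j+D_ju_i=0$. The first two conditions give $u_1=c_1x_2x_3+\text{affine}$, and similarly for $u_2$ and $u_3$. The third gives $c_i+c_j=0$ for $i\ne j$. So all $c_i$ vanish, and $u$ is an infinitesimal rigid motion. By compactness and Taylor expansion,
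\[
\delta(x)^2\lesssim\sum_{x'\in X\cap B_C(x)}V(X-x').
\]
Summing over $x$ gives (V4).

\end{document}
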